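\documentclass{amsart}
\usepackage[margin=1.22in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
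\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-Solvable Descent and Modular Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11F80; 11F46, 11F70, 11F72}

\begin{document}

\begin{abstract}
We prove a non-solvable descent theorem for potentially automorphic Galois representations of totally real fields, in any dimension and with any Hodge--Tate weights. Together with~\cite{BCGP,BCGP2}, it shows that every abelian surface over~$\Q$ is automorphic, as is every abelian surface~$A$ with~$\End_{\C}(A)=\Z$ over a totally real field.
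\end{abstract}

\maketitle

\section{Introduction}

Let~$A$ be an abelian surface over a totally real field~$F$, with completed $L$-function
$$\Lambda(A,s)=\Gamma_{\C}(s)^{2[F:\Q]}\prod_v\det\left(1-|v|^{-s}\Frob_v\mid H^1(A_{\overline F},\Q_\ell)^{I_v}\right)^{-1},$$
where~$|v|$ is the norm of~$v$ and~$v\nmid\ell$. As in~\cite{CCG}, we call~$A$ \emph{automorphic} if~$\Lambda(A,s)$ is the completed standard $L$-function of an automorphic representation of~$\GL_4(\A_F)$. When~$F=\Q$, we call~$A$ \emph{modular} if~$\Lambda(A,s)$ is the completed spin $L$-function of a Siegel cusp form of weight two.

Boxer, Calegari, Gee and Pilloni~\cite{BCGP} proved that~$A$ becomes automorphic over a finite extension of~$F$. Calegari, Chidambaram and Ghitza~\cite{CCG} used their lifting theorems to write down modular surfaces over~$\Q$ with~$\End_{\C}(A)=\Z$. The later paper~\cite{BCGP2} treats a positive proportion of surfaces over~$\Q$, under hypotheses on the polarization, on~$A[3]$, and at the primes~$2$ and~$3$. We remove all of these hypotheses.

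\begin{theorem}\label{thm:surfaces}
Let~$A$ be an abelian surface over a totally real field~$F$.
\begin{enumerate}
\item If~$F=\Q$, then~$A$ is automorphic.
\item If~$\End_{\C}(A)=\Z$, then~$A$ is automorphic and~$\Lambda(A,s)$ is entire.
\item If~$F=\Q$ and~$\End_{\C}(A)=\Z$, then~$A$ is modular, of paramodular level equal to its conductor.
\end{enumerate}
\end{theorem}

Part~(3) is the direction of the paramodular conjecture~\cite{BK} that goes from surfaces to forms. We prove nothing about the other direction.

Potential automorphy theorems give no control over the Galois group of the extension they produce, while the descent theorem of Arthur and Clozel~\cite{AC} is for cyclic extensions. Our main result closes this gap. Fix~$\Qbar_p\simeq\C$. We say that~$\rho:G_F\to\GL_d(\Qbar_p)$ is \emph{cuspidal automorphic} if its Frobenius eigenvalues at almost all places are the Satake parameters of a cuspidal representation of~$\GL_d(\A_F)$. We say that it is \emph{pure} if, for some~$w$, these eigenvalues have absolute value~$|v|^{w/2}$ for almost all~$v$.

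\begin{theorem}\label{thm:descent}
Let~$F'/F$ be a finite Galois extension of totally real fields, and let~$\rho:G_F\to\GL_d(\Qbar_p)$ be almost everywhere unramified and pure. Suppose that~$\rho|_{G_E}$ is cuspidal automorphic for every intermediate field~$E$ with~$F'/E$ solvable. Then~$\rho$ is cuspidal automorphic.
\end{theorem}

The hypothesis is the one from which Brauer's theorem gives the meromorphic continuation of~$L(\rho,s)$. There is no assumption of regularity or self-duality. In regular weight we obtain the following case of the Fontaine--Mazur--Langlands conjecture, with no hypothesis of residual automorphy.

\begin{theorem}\label{thm:regular}
Let~$F$ be totally real, let~$p\ge 2(d+1)$, and let~$\rho:G_F\to\GL_d(\Qbar_p)$ be almost everywhere unramified. Suppose that:
\begin{enumerate}
\item $\rho$ maps to~$\GSp_d$ with totally odd multiplier, or to~$\GO_d$ with totally even multiplier;
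\item $\rho$ is potentially crystalline above~$p$, with distinct labelled Hodge--Tate weights;
\item $\overline\rho|_{G_{F(\zeta_p)}}$ is irreducible.
\end{enumerate}
Then~$\rho$ is cuspidal automorphic.
\end{theorem}

In particular, the weak form of Serre's conjecture holds for every~$\overline\rho$ which has such a lift. Serre's conjecture is known for~$d=2$ over~$\Q$~\cite{KW}, and there are results over some small real quadratic fields~\cite{DP2}. Getz~\cite{Getz} has proposed a different, conjectural, approach to non-solvable descent.

The proof of Theorem~\ref{thm:descent} has three parts.
\begin{enumerate}
\item We show that the members~$\tau$ of a certain family of regular algebraic representations of~$\GL_n$ admit base change along a given extension~$K'/K$ of CM fields (\S\ref{sec:bc}). This property passes through congruences modulo every prime, by a local result proved in~\S\ref{sec:local}, and the family is connected by congruences.
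\item For~$\pi$ cuspidal over~$K'$, the twists by these~$\tau$ of the formal induction of~$\pi$ to~$K$ therefore have entire $L$-functions. When~$n$ is much larger than the rank of the induction, we show that this forces the induction to be automorphic (\S\S\ref{sec:euler}--\ref{sec:average}).
\item Brauer's theorem then writes~$\rho$ as a virtual automorphic representation, which Rankin--Selberg theory shows to be cuspidal (\S\ref{sec:descent}).
\end{enumerate}

Several ideas are borrowed. Base change by chains of congruences is the method of Hida--Maeda and Dieulefait~\cite{Di}, and its relation to the connectedness of Hecke algebras is discussed in~\cite{DP1}. Our connectedness argument is a definite analogue of Mazur's~\cite[II.10.6]{Maz}. We use Harris's tensor product trick as in~\cite[\S4.1]{BLGGT}. Converse theorems were first proved through the Petersson formula by Venkatesh~\cite{Ven}; see also~\cite{BL}. The use of deep level to remove most Bruhat cells is familiar from Blomer's density theorem~\cite{Bl}.

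Theorem~\ref{thm:surfaces} depends on Arthur's classification for~$\GSp_4$ in the same way as~\cite{BCGP,BCGP2}. The proof of Theorem~\ref{thm:descent} does not use it.

\section{Connecting crystalline representations to characters}\label{sec:local}

Let~$L/\Q_p$ be finite. For potentially crystalline~$\rho,\rho':G_L\to\GL_n(\overline\Z_p)$, we write~$\rho\sim\rho'$ if they have the same reduction and Hodge--Tate weights and lie on a common irreducible component of a potentially crystalline lifting ring. This is an equivalence relation, compatible with restriction, sums and tensor products. One calls~$\rho$ \emph{potentially diagonalizable} if, on an open subgroup, it is equivalent to a sum of crystalline characters. This does not depend on the choice of lattice. See~\cite[\S1.4]{BLGGT}.

\begin{prop}\label{prop:pd}
Every potentially crystalline~$\rho$ is potentially diagonalizable.
\end{prop}

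For~$n=3$ and minimal regular weight, compare~\cite{BLHL}. We first connect~$\rho$ to a sum of characters through Kisin modules which need not be crystalline, in the manner of~\cite{Ki09}. We then perturb this path using the density of~$\Qbar_p$ in~$B_{\dR}^+$.

By a \emph{crystalline family} we mean a continuous representation of an open subgroup of~$G_L$ on a finite free module over a connected reduced affinoid algebra~$R$, whose specializations are crystalline of constant weight. On a smaller open subgroup it takes values in~$1+pM_n(R^\circ)$. It then defines a map to the generic fibre of a crystalline lifting ring of the trivial representation, and this fibre is smooth~\cite{Ki08}. So if one specialization is potentially diagonalizable, then all are.

After twisting and enlarging~$L$, we may assume that~$\rho$ is crystalline with trivial reduction and weights in~$[0,h]$. Let~$E$ be a large coefficient field with integers~$\OO$ and maximal ideal~$\mathfrak m$. Let~$W$ be the ring of Witt vectors of the residue field of~$L$, and let~$\varpi$ be a uniformizer of~$L$ with Eisenstein polynomial~$\mathcal E(u)$. For~$\kappa:L\to E$, regard the $\kappa$-labelled weights as a partition~$\mu_\kappa$.

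Let~$R^\circ$ be a $p$-adically complete $\OO$-algebra. A matrix~$M$ over~$(W\otimes R^\circ)[[u]]$ has one component for each embedding~$W\to\OO$. A \emph{factorization} of~$M$ is an expression of each component as
$$g_0\delta_1g_1\cdots\delta_sg_s,\qquad g_j\in\GL_n(R^\circ[[u]]).$$
Here the~$\delta_j$ run, in a fixed order, over the matrices~$\diag((u-\kappa\varpi)1_c,1_{n-c})$, where~$\kappa$ extends the given embedding and~$c$ runs over the column lengths of~$\mu_\kappa$. A factorized matrix over~$\OO$ is \emph{exact} if its elementary divisors at each~$u=\kappa\varpi$ are given by~$\mu_\kappa$. This is a non-empty Zariski open condition on the jets of the~$g_j$ at these points.

The Frobenius matrix~$M_0$ of the contravariant Kisin module of~$\rho$ has these elementary divisors~\cite{Ki06}, and it admits a factorization. Indeed, if~$M_0(\kappa\varpi)$ has corank~$c$, then after a row operation over~$\OO$ its first~$c$ rows vanish. We divide them by~$u-\kappa\varpi$ and repeat.

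\begin{lemma}\label{lem:path}
After enlarging~$L$ and~$E$, there are exact matrices~$M_0,M_1,\dots,M_b$ over~$\OO$, with~$M_b$ diagonal, such that any two consecutive ones are specializations of a factorized matrix~$M$ over a ring~$R^\circ$ with the following properties.
\begin{enumerate}
\item $\mathrm{Spf}\,R^\circ$ is a smooth formal curve over~$\OO$ with geometrically connected special fibre.
\item $M\equiv y^{-1}\varphi(y)\bmod\mathfrak m$ for some invertible matrix~$y$ over~$(W\otimes R^\circ/\mathfrak m)((u))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since~$\overline\rho$ is trivial, $M_0\equiv y^{-1}\varphi(y)$ for some~$y$. In characteristic~$p$, a matrix~$y$ with a factorization of~$y^{-1}\varphi(y)$ gives, in each component, a chain of lattices
$$\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_s=\varphi^*\Lambda_0,$$
where~$\Lambda_j$ is spanned by the columns of~$yg_0\delta_1\cdots g_{j-1}\delta_j$. The quotients are killed by~$u$ and have prescribed dimensions. Such chains form a closed subscheme~$\mathcal Y$ of a product of affine Grassmannians. Constant matrices commute with~$\varphi$, so they act on~$\mathcal Y$.

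Take the limit of the chain of~$M_0$ under a regular diagonal cocharacter. Its first lattice is spanned by a diagonal matrix~$y'$ of powers of~$u$. Write~$y'^{-1}\varphi(y')=u^a$. The existence of the limit chain shows that each component of~$a$ lies in the convex hull of the permutations of~$\sum_\kappa\mu_\kappa$. Passing to~$L(\varpi^{1/e})$ replaces~$u$ by~$u^e$ in~$M_0$, $y$ and~$y'$, by the uniqueness of lattices of finite height. It therefore replaces~$a$ by~$ea$, and each~$\kappa$ by~$e$ embeddings with the same weights. Taking~$e$ sufficiently divisible and starting again, we may assume that~$a=\sum_\kappa w_\kappa\mu_\kappa$ for permutations~$w_\kappa$. Put~$M_b=\prod_\kappa(u-\kappa\varpi)^{w_\kappa\mu_\kappa}$.

The limit chain and the chain of~$(y',M_b)$ have the same two ends. The chains with given ends form a fibre of a convolution morphism. This morphism is proper and birational onto a Schubert variety, which is normal~\cite{Fa}, so its fibres are connected. Hence the chains of~$M_0$ and~$M_b$ are joined in~$\mathcal Y$ by the images of finitely many smooth connected affine curves.

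At each junction, choose~$y$ and the~$g_j$, and lift the~$g_j$ to~$\OO$ so as to get an exact matrix. Along each curve, the choices of~$y$ and of the successive~$g_j$ form Zariski locally trivial torsors under parahoric groups. After shrinking the curve around its two marked points, we can therefore make these choices with the prescribed values at those points. Finally, lift the curve and the two points to~$\OO$, and lift the~$g_j$ with their prescribed values by the Chinese remainder theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pd}]
Let~$M$ be one of the families in Lemma~\ref{lem:path}, put~$R=R^\circ[1/p]$, and send~$u$ to~$[\varpi^\flat]\in A_{\inf}$. We first construct a period matrix.

The map~$x\mapsto\varphi(x)-xM$ on row vectors over~$\C_p^\flat\hot R^\circ/\mathfrak m$ is surjective, because~$y$ transforms it into~$\varphi-1$. For the norm defined by an $\F_p$-basis of~$R^\circ/\mathfrak m$ we have~$\|\varphi(x)\|=\|x\|^p$, so preimages of integral vectors are integral. By successive approximation, $y$ lifts to a matrix~$H$ over~$A_{\inf}\hot R^\circ$ with~$\varphi(H)=HM$. There is also a matrix~$X$, convergent on~$|u|<1$, with~$X(0)=1$ and~$M\varphi(X)=XM(0)$; see~\cite[\S2]{Ki08}. Then~$P=HX$ has entries in~$B_{\max}^+\hot R$, and~$\varphi(P)=PM(0)$.

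Let~$H^*,X^*$ be obtained in the same way from~$(p\mathcal E/\mathcal E(0))^h\cdot{}^tM^{-1}$. Put~$\lambda=\prod_{i\ge0}\varphi^i(\mathcal E/\mathcal E(0))$, and choose~$\mathfrak t\in A_{\inf}\smallsetminus pA_{\inf}$ with~$\varphi(\mathfrak t)=(p\mathcal E/\mathcal E(0))\mathfrak t$. Then~$X\cdot{}^tX^*=\lambda^h$ and~$H\cdot{}^tH^*\in\mathfrak t^h\GL_n(R^\circ)$. Now~$\lambda\mathfrak t\in\Q_p^\times t$, and~$\mathfrak t$ and~$\varphi(\lambda)$ are units of~$B_{\dR}^+$. Thus~$t^hP^{-1}$ has entries in~$B_{\max}^+\hot R$, and~$H$ and~$\varphi(X)$ are invertible over~$\mathcal B=\varprojlim_j(B_{\dR}^+/t^j)\hot R$.

The matrix~$M$ is exact outside a finite set of points. Removing finitely many small open discs, we may replace~$R$ by a connected affinoid subdomain, containing the two marked points, over which
$$\mathcal B^nP=\mathcal B^nt^\mu g\qquad\text{for some }g\in\GL_n((L\otimes R)[[u-\varpi]]).$$
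Here~$t^\mu$ is~$t^{\mu_\kappa}$ in the $\kappa$-component. As before, we can prescribe the value~$g_i$ of~$g$ at each junction~$M_i$. We take~$g_0$ and~$g_b$ to be constant, that is, in~$\GL_n(L\otimes E)$. This is possible for~$M_0$ because Kisin's lattice is defined by the Hodge filtration~\cite[\S1.2]{Ki06}, and for~$M_b$ because it is diagonal.

Let~$\mathbf B$ be the module of row vectors~$x$ over~$(B_{\max}^+\hot R)[1/t]$ which lie in~$\mathcal B^n$ and satisfy~$\varphi(x)=xM(0)$. For~$g'\in\GL_n(\mathcal B/t^h)$ consider the map
$$j_{g'}:\mathbf B\longrightarrow\mathcal B^n/\mathcal B^nt^\mu,\qquad x\longmapsto xg'^{-1}.$$
The fundamental exact sequence
$$0\to\Q_p\to t^{-h}(B_{\max}^+)^{\varphi=p^h}\to t^{-h}B_{\dR}^+/B_{\dR}^+\to0$$
splits as a sequence of Banach spaces. Tensor it with~$R^n$. The map~$x\mapsto xP^{-1}$ identifies~$\mathbf B$ with the preimage of~$\mathcal B^nP^{-1}/\mathcal B^n$. So~$\mathbf B$ is a Banach $R$-module with a continuous action of~$G_L$, and~$j_g$ is a split surjection with kernel~$R^n$. By the geometric series, for~$g'$ close to~$g$ the map~$j_{g'}$ is also a split surjection, whose kernel~$V_{g'}$ is free of rank~$n$ and compatible with specialization.

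By Colmez's theorem~\cite{Col}, $\Qbar_p$ is dense in~$B_{\dR}^+/t^h$. We may therefore take~$g'\in\GL_n(L'\otimes R)$ with~$L'/L$ finite. Then~$V_{g'}$ is stable under~$G_{L'}$. Each specialization is~$V_{\mathrm{cris}}(D)$, where~$D$ is the filtered $\varphi$-module over~$L'$ defined by~$M(0)$, $\mu$ and~$g'$. It has the same dimension as~$D$, so~$D$ is admissible~\cite[Proposition~4.5]{CF}. Hence~$V_{g'}$ is a crystalline family.

To make these families meet, first choose very good algebraic approximations~$g_i'$ to the~$g_i$, with~$g'_0=g_0$ and~$g'_b=g_b$. Then choose~$g'$ on each curve with these values at the marked points. The resulting families join a restriction of~$\rho$ to a sum of characters.
\end{proof}

\section{Base changing a family of twists}\label{sec:bc}

Let~$K$ be an imaginary CM field such that~$K^+\ne\Q$ and~$K/K^+$ is unramified at all finite places. Let~$K'/K$ be any finite CM extension, and let~$n=2m+1\ge7$ be prime.

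We abbreviate ``regular algebraic, conjugate self-dual, cuspidal'' to RACSDC. For such a representation~$\tau$ of odd rank, and~$\iota:\Qbar_p\simeq\C$, there is a Galois representation~$r_\iota(\tau)$, which we normalize so that~$r_\iota(\tau)^c\simeq r_\iota(\tau)^\vee$. It satisfies local-global compatibility at all finite places~\cite{Car}. We call~$\tau$ \emph{good} if~$r_\iota(\tau)|_{G_{K'}}$ comes from a RACSDC representation~$\tau_{K'}$. This does not depend on~$p$ or~$\iota$, and~$\tau_{K'}$ is then a base change of~$\tau$ at every place.

\subsection{The family}
Fix a place~$v_0$ of~$K^+$ which splits in~$K$. Choose a prime~$\ell\equiv1\bmod n$ which splits completely in~$K'$ and is large in terms of~$n$, $K$ and~$v_0$. Then choose a prime~$\ell'>\ell$ which splits completely in~$K'(\zeta_\ell)$ and in each of the finitely many extensions of~$K$ of degree~$n$ unramified outside~$\ell\cdot(2n+2)!$. Both primes can be taken outside any given finite set. Fix a place~$v_1\mid\ell'$ of~$K^+$. For~$v\mid\ell$ and~$v=v_1$, choose a place~$\tilde v$ of~$K$ above~$v$. Let~$\psi_K$ be the standard additive character of~$\A_K/K$.

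Let~$K_0\subset K(\zeta_\ell)$ have degree~$n$ over~$K$, and let~$k>0$ be divisible by the number of roots of unity in~$K_0$. There is a character of~$U(1)(K_0^+)\backslash U(1)(\A_{K_0^+})$ which is unramified outside~$\ell$, has order~$\ell$ and conductor exponent~$2$ on the units at each place above~$\ell$, and has exponents~$-mk,\dots,(m-1)k,mk$ at the~$n$ places above each real place of~$K^+$. Indeed, these conditions define a character of a compact subgroup which is trivial on its rational points. Let~$\tau_0$ be the automorphic induction to~$K$ of the base change of this character to~$K_0$. It is RACSDC, and it is good because~$K_0K'/K'$ is cyclic.

We use the following pairs~$(\UU_v,\theta_v)$, consisting of a compact open subgroup of~$\GL_n(K_{\tilde v})$ and a character of it. For the facts stated about them, see~\cite{KL,BH}.

For~$v\mid\ell$, the representation~$\tau_{0,\tilde v}$ is simple supercuspidal. Let~$\UU_v$ be the pro-$\ell$ Iwahori subgroup. Let~$\theta_v$ be an affine generic character occurring in~$\tau_{0,\tilde v}$, normalized to equal~$\psi_K(\sum x_{i,i+1}/\ell)$ on upper unipotent matrices. Any irreducible representation containing~$\theta_v$ is supercuspidal of conductor exponent~$n+1$, and contains~$\theta_v$ once. It is determined up to unramified twist by its central character on~$\Z_\ell^\times$. On wild inertia, its parameter is a sum of~$n$ distinct characters, permuted transitively by inertia. The pair is normalized by a matrix~$\Pi_v$ with ones on the superdiagonal, a uniformizer in the lower left corner, and zeros elsewhere.

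For~$v=v_1$, let~$q$ be a positive power of~$\ell'$. Let~$\beta$ be the companion matrix, with ones on the subdiagonal, of a lift of the minimal polynomial of a normal basis generator of~$\F_{\ell'^n}/\F_{\ell'}$. Put
$$\UU_{v_1}=1+qM_n(\Z_{\ell'}),\qquad\theta_{v_1}(1+x)=\psi_K(\tr(\beta x)/q^2).$$
Any irreducible representation containing~$\theta_{v_1}$ is supercuspidal of conductor~$q^{2n}$. Its parameter is induced from a character of the unramified extension of degree~$n$. Since the eigenvalues of~$\beta$ modulo~$\ell'$ are linearly independent, the last non-trivial ramification group has image the full diagonal group~$\mu_{\ell'}^n$.

Let~$\T=\T(k,q)$ be the set of RACSDC representations of~$\GL_n(\A_K)$ which have the same infinity type as~$\tau_0$, contain all the~$\theta_v$, and are unramified away from~$\ell$ and~$v_1$.

\begin{prop}\label{prop:bc}
Every~$\tau\in\T$ is good.
\end{prop}

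Recall that a finite irreducible subgroup~$H\subset\GL(V)$ over~$\overline\F_p$ is \emph{adequate} if~$H^1(H,\overline\F_p)$ and~$H^1(H,\End(V)/\overline\F_p)$ vanish and the semisimple elements of~$H$ span~$\End(V)$.

\begin{lemma}\label{lem:adequate}
For~$\tau\in\T$ and all~$p$ and~$\iota$, the group~$H=\rbar_\iota(\tau)(G_{K'(\zeta_p)})$ is adequate.
\end{lemma}

\begin{proof}
If~$p\ne\ell$, an inertia group above~$\ell$ acts irreducibly. If~$p=\ell$, a decomposition group above~$v_1$ does. So~$H$ is irreducible, which suffices for~$p>2n+2$ by~\cite[Theorem~1.1]{GHT}.

Let~$p<2n+2$. Suppose that~$\rbar_\iota(\tau)$ is induced from a character of an extension~$K_1/K$ of degree~$n$. The group~$\mu_{\ell'}^n$ has order prime to~$n!$, so the~$n$ permuted lines are its eigenlines. Inertia above~$v_1$ acts through an abelian group, so it fixes each line. Thus~$K_1/K$ is unramified outside~$p\ell$, and~$\ell'$ splits in~$K_1$. This contradicts irreducibility at~$v_1$. As~$n$ is prime, $\rbar_\iota(\tau)$ is primitive.

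Let~$H_0\subset H$ be generated by the $G_K$-conjugates of~$\mu_{\ell'}^n$. It is irreducible by Clifford's theorem. It is primitive, since in a monomial basis all its generators would be diagonal. It is generated by homologies of order~$\ell'$. By~\cite{Wag,ZS}, its derived group~$H_1$ is conjugate to~$\SL_n(\F)$ or~$\SU_n(\F)$ for a finite field~$\F$, and~$\ell'$ divides~$|\F|^2-1$. The group~$H$ normalizes~$H_1$, so~$[H:H_1]$ is prime to~$p$.

If~$p=n$, then~$H$ is adequate by~\cite[Theorem~1.7]{GHT}, which says that an irreducible group of degree~$p>3$ is adequate unless it has an abelian normal subgroup of index~$p$. If~$p\ne n$, then~$H_1$ is perfect and~$H^1(H_1,\mathfrak{sl}_n)=0$ by~\cite{JP}. Its semisimple elements span, because~$\mathfrak{sl}_n$ is irreducible. So~$H_1$ and~$H$ are adequate.
\end{proof}

Let~$G_c/K^+$ be the definite unitary group of the identity form of rank~$n$. Let~$\UU\subset G_c(\A_f)$ be the product of the~$\UU_v$ with hyperspecial subgroups elsewhere, and let~$\theta=\prod\theta_v$. For an irreducible algebraic representation~$V$ over a large number field~$E$, put
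$$\mathcal M(V)=\{\phi:G_c(\A_f)\to V\ :\ \phi(\gamma gu)=\theta(u)\gamma\phi(g)\text{ for }\gamma\in G_c(K^+),\ u\in\UU\}.$$
By~\cite[Corollaire~5.3, Th\'eor\`eme~5.4]{Lab}, the Hecke eigensystems in~$\mathcal M(V)$ are those of the RACSDC representations of weight~$V$ satisfying our conditions at the finite places. In particular, $\T$ corresponds to a single~$V=V_k$. Choose a $\UU$-stable lattice~$\widehat V$ in the finite adelic points of~$V$. The condition~$\phi(g)\in g\widehat V$ defines a lattice~$\Lambda\subset\mathcal M(V)$, whose completions above~$p$ are stable under the Hecke operators away from~$p$.

Let~$\mathcal D$ be the double coset of~$\diag(\varpi_{v_0},1,\dots,1)$ under~$\UU$. An element~$\gamma\in G_c(K^+)$ conjugate into~$\mathcal D\mathcal D^{-1}$ has a characteristic polynomial whose coefficients and denominators are bounded in terms of~$n$ and~$v_0$. This polynomial is~$(X-1)^n$ modulo~$\ell$. Since~$\ell$ is large, $\gamma=1$. Hence~$G_c(K^+)$ acts freely on~$G_c(\A_f)/\UU$, and for each~$g$ the points of~$g\mathcal D/\UU$ have distinct images in the quotient.

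\begin{lemma}\label{lem:lifting}
Let~$\tau\in\T$, and let~$\tau'$ be RACSDC and unramified or supercuspidal at each finite place. If~$\rbar_\iota(\tau)\simeq\rbar_\iota(\tau')$ for some~$p$ and~$\iota$, then~$\tau$ is good if and only if~$\tau'$ is.
\end{lemma}

\begin{proof}
We first find a congruent form of very regular weight. Since the action above is free, forming modular forms is exact in the coefficients. So the eigensystem of~$\tau$ modulo~$p$ occurs with coefficients in an irreducible representation~$W$ of~$G_c(\OO_{K^+}\otimes\Z_p)$. Fix an algebraic representation~$V'$ whose reduction contains all of the finitely many such irreducibles. For any~$V$, the representation~$W$ is a quotient of~$(W\otimes\overline V^\vee)\otimes\overline V$, so it occurs in the reduction of~$V'\otimes V$. The constituents of~$V'\otimes V$ have highest weights at bounded distance from that of~$V$. Thus~$\tau$ is congruent to a form~$\tau''$ of the same level whose Hodge--Tate weights have arbitrarily large gaps.

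Comparing both~$\tau$ and~$\tau'$ with~$\tau''$, we are reduced to the following situation. We have regular conjugate self-dual representations~$\rho_1,\rho_2$ of~$G_{K'}$, with the same reduction~$\overline\rho$ as in Lemma~\ref{lem:adequate}, and with~$\rho_1\otimes\rho_2$ regular. Both are potentially crystalline above~$p$ and potentially unramified elsewhere. We assume that~$\rho_1$ is automorphic and must show that~$\rho_2$ is.

We may make solvable CM base changes with prescribed completions, disjoint from any given finite extension~\cite[Lemma~4.1.2]{CHT}, \cite[Lemma~2.2.2]{BLGGT}. By Proposition~\ref{prop:pd}, we may assume that each~$v\mid p$ is split over~$K'^+$ and that~$\rho_i|_{G_v}\sim\bigoplus_j\chi_{i,v,j}$. We choose the characters at~$v$ and~$v^c$ to be conjugate dual.

Let~$\Gamma\subset S_n$ be cyclic of order~$n$ if~$p\ne n$, and dihedral of order~$2n$ if~$p=n$. Choose a totally real $\Gamma$-extension of~$\Q$ in which~$p$ splits completely, disjoint from the field cut out by~$\overline\rho$ over~$K'(\zeta_p)$; see~\cite{Sal}. It gives a CM extension~$K_1/K'$ of degree~$n$. Choose algebraic characters~$\eta_1,\eta_2$ of~$G_{K_1}$ with~$\eta_i\eta_i^c=1$, such that~$\eta_i$ has the Hodge--Tate weights of~$\chi_{i,v,j}$ at the $j$th place above~$v$.

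Let~$t\nmid2pn$ be prime. Let~$v'\nmid p$ be a place of~$K'$ at which~$\overline\rho$ is unramified, lying above a prime that splits completely in~$K_1(\zeta_t)$. By the Grunwald--Wang theorem, there is a character~$\eta$ of~$G_{K_1}$ of order~$t$, with~$\eta\eta^c=1$, which is ramified at exactly one place above~$v'$. Twisting by Teichm\"uller lifts, we may assume that~$\overline\eta_1=\overline\eta_2=\overline\eta$.

The image of~$G_{K'(\zeta_p)}$ under~$\Ind\overline\eta$ is~$\mu_t^n\rtimes\Gamma$. This is adequate: its order is prime to~$p$ if~$p\ne n$, and~\cite[Theorem~1.7]{GHT} applies if~$p=n$. Inertia at~$v'$ normally generates~$\mu_t^n$, so the joint image under~$\overline\rho$ and~$\Ind\overline\eta$ is the product of the two images. The cohomological conditions for adequacy say that~$H^1(H,\overline\F_p)$ and~$H^1(H,\End V)$ vanish and that~$H^2(H,\overline\F_p)\to H^2(H,\End V)$ is injective. These pass to products by the K\"unneth formula, as does the spanning condition. So~$\overline\rho\otimes\Ind\overline\eta$ has adequate image on~$G_{K'(\zeta_p)}$.

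After another solvable base change, everything is unramified away from~$p$, and at each~$v\mid p$
$$\rho_1\otimes\Ind\eta_2\ \sim\ \bigoplus_{j,j'}\chi_{1,v,j}\,\chi_{2,v,j'}\ \sim\ \rho_2\otimes\Ind\eta_1 .$$
Over an extension of~$K'$ of degree at most two, $K_1/K'$ becomes cyclic. So the left side is automorphic, by cyclic induction and solvable descent. We now apply Thorne's theorem~\cite[Theorem~5.1]{Tho}. In odd dimension, and for every prime~$p$, it says that a conjugate self-dual representation with adequate residual image on~$G_{K'(\zeta_p)}$ is automorphic if it is congruent to an automorphic one and lies on the same component at every finite place. Thus~$\rho_2\otimes\Ind\eta_1$ is automorphic. Passing again to the cyclic case, \cite[Lemma~2.2.4]{BLGGT} shows that~$\rho_2$ is automorphic over the Galois closure of~$K_1/K'$, and hence over~$K'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bc}]
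The character~$\theta_{v_1}$ is trivial modulo primes above~$\ell'$. So~$\tau_0$ is congruent to a member of~$\T$, which is good by Lemma~\ref{lem:lifting}. Take~$E$ to contain all the Hecke eigenvalues, and let~$e\ne0$ be the projector of~$\mathcal M(V_k)$ onto the good eigenspaces. By Lemma~\ref{lem:lifting}, at each prime of~$E$ it is a sum of idempotents attached to maximal ideals of the integral Hecke algebra away from that prime. Therefore~$e\Lambda\subset\Lambda$.

Give~$\Lambda\otimes_\Z\R$ the sum of the Petersson inner products at the infinite places of~$E$. The Hecke operators are normal, so~$e$ is an orthogonal projector. Also~$\Lambda$ is the orthogonal sum of the sublattices~$\Lambda_x$ of forms supported on a single double coset~$x$. Call a non-zero lattice vector indecomposable if it is not the sum of two non-zero orthogonal lattice vectors. Such vectors generate~$\Lambda$. Each lies in some~$\Lambda_x$, and is fixed or killed by~$e$. Hence~$e$ preserves each~$\Lambda_x$. In other words,
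$$(e\phi)(g)=e(g)\phi(g),\qquad e(g)\in\End(V_k),\qquad e(\gamma gu)=\gamma e(g)\gamma^{-1}.$$

Now~$e$ commutes with the Hecke operator~$\mathcal D$, and the values~$\phi(gh)$ for~$h\in\mathcal D/\UU$ can be prescribed independently. So~$e(gh)=e(g)$ for~$h\in\mathcal D$, and hence for all~$h\in G_c(K^+_{v_0})$. By strong approximation, $e(g)$ commutes with a dense subgroup of~$\SU(n)^{[K^+:\Q]}$, so it is~$0$ or~$1$. By strong approximation again, it depends only on the class of~$\det g$. Write~$e(g)=\sum_\chi c_\chi\chi(\det g)$, where~$\chi$ runs over the characters of a class group of~$U(1)$. Then~$c_1>0$.

Suppose that~$\tau$ is not good, and let~$\phi$ be a corresponding eigenform. Since~$e\phi=0$, the form~$\phi$ is a linear combination of its twists by characters~$\chi\ne1$. So~$\tau$ has a non-trivial self-twist. As~$n$ is prime, $\tau$ is induced from a Hecke character of a cyclic extension of degree~$n$~\cite{AC}. Its Galois representation stays irreducible over~$K'$, so it is good by cyclic induction over~$K'$. This is a contradiction.
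\end{proof}

\section{Recognizing automorphic Euler products}\label{sec:euler}

The notation of this section is independent of the previous one. Fix a number field~$K$, a finite set of places~$S$, and~$N\ge1$. All ideals are prime to~$S$, and~$|\fa|$ is the norm of~$\fa$. Constants~$C,C_1,C_2$ depend only on~$N$ and~$K$.

An \emph{Euler datum}~$\sigma$ assigns to each prime~$v\notin S$ a formal difference~$\sigma_v=\sigma_v^+-\sigma_v^-$ of disjoint multisets in~$\C^\times$, of bounded cardinality and with elements of size at most~$|v|^{O(1)}$. Put~$\deg\sigma_v=\#\sigma_v^+-\#\sigma_v^-$ and
$$L(s,\sigma)=\prod_{v\notin S}\ \prod_{\alpha\in\sigma_v}(1-\alpha|v|^{-s})^{-1}=\sum_\fa\lambda_\sigma(\fa)|\fa|^{-s},$$
with~$\lambda_\sigma=0$ on non-integral ideals. Euler data can be added, subtracted, tensored and conjugated. An isobaric representation defines an Euler datum by the inverse roots of its local $L$-factors. It is unramified at~$v$ exactly when the degree at~$v$ equals its rank.

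Write~$c(\xi)\ge 2$ for the analytic conductor of~$\xi$. Let~$\mathcal A_k(H,R)$ be the set of isobaric sums~$\pi=\boxplus_i\pi_i|\cdot|^{s_i}$ of rank~$k$, where~$\pi_i$ is unitary cuspidal with central character trivial on~$\R_{>0}$, and~$c(\pi_i)\le H$, $|\im s_i|\le H$, $|\re s_i|\le R$.

\begin{df}
An Euler datum~$\sigma$ is \emph{$(k,M,B)$-approximable} if there are constants~$A_0$ and~$R$ with the following property. For every~$A$ and all sufficiently large~$Y$, with~$H=Y^{1/B}$, there is a complex measure of total mass at most~$Y^{A_0}$ on the tuples~$(\pi,\fd_1,\dots,\fd_M)$ with~$\pi\in\mathcal A_k(H,R)$ and~$\fd_j$ integral of norm at most~$H$, such that
\begin{equation}\label{eq:approx}
\Big|\prod_{j=1}^M\lambda_\sigma(\fa_j)-\int\prod_{j=1}^M\lambda_\pi(\fa_j/\fd_j)\Big|\le Y^{-A}\qquad\text{whenever }\prod_j|\fa_j|\le Y.
\end{equation}
\end{df}

\begin{prop}\label{prop:euler}
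Let~$0\le k\le N$ and~$M\ge k+N$, and let~$B$ be sufficiently large in terms of~$k$, $N$ and~$K$. Suppose that~$\sigma$ is $(k,M,B)$-approximable, and that~$\#\sigma_v^+\le N$ and~$\deg\sigma_v\ge k$ for all~$v\notin S$. Then~$\sigma$ is the datum of an isobaric representation of~$\GL_k(\A_K)$ which is unramified outside~$S$.
\end{prop}

\begin{proof}
We use induction on~$k$. Unused variables~$\fa_j$ in~\eqref{eq:approx} are set equal to~$1$.

\emph{Step 1: each~$\sigma_v$ is a multiset of size~$k$.} Suppose that~$k'=\#\sigma_v^+>k$. For large~$e$, the sequence~$\lambda_\sigma(v^e)$ satisfies a minimal linear recurrence with roots~$\sigma_v^+$. So
$$\det\big(\lambda_\sigma(v^{e+i+j})\big)_{0\le i,j<k'}=c\prod_{\alpha\in\sigma_v^+}\alpha^e,\qquad c\ne0.$$
Apply~\eqref{eq:approx} with~$Y=|v|^{2Ne}$, using one variable for each column. Since~$|v|^e>H$, the columns of each approximating determinant satisfy a common recurrence of order at most~$k$. These determinants therefore vanish, and the left side is~$O(Y^{-A})$ for all~$A$. This is absurd. So~$k'\le k\le\deg\sigma_v$, which proves the claim and also the case~$k=0$. Assume from now on that~$k\ge1$.

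\emph{Step 2: Rankin--Selberg sums.} The integrand of~\eqref{eq:approx} is entire in the~$s_i$. Write it as a Cauchy integral over the boundaries of the nested rectangles~$|\re s_i|\le R+i$, $|\im s_i|\le H+i$. After halving~$B$ and increasing~$A_0$ and~$R$, we may thus assume that~$|s_i-s_j|\ge1$ for~$i\ne j$ on the support of the measure.

Let~$\xi$ be a datum with~$\xi_v^-$ empty and~$\#\xi_v\le r\le k$. Listing the elements of each~$\xi_v$, padded with zeros, gives completely multiplicative functions~$\xi_1,\dots,\xi_r$. The function~$\lambda_{\sigma\otimes\xi}$ is the convolution of the~$\lambda_\sigma\xi_j$. Let~$w\in C_c^\infty(0,\infty)$ have Mellin transform~$\widetilde w$. Sum~\eqref{eq:approx} over its last~$r$ variables, weighted by the~$\xi_j$ and by~$w$. For~$Z\prod|\fa_j|\ll Y^{2/3}$, we find that
\begin{equation}\label{eq:left}
\prod_{j\le M-r}\lambda_\sigma(\fa_j)\int_{\re s\gg0}L(s,\sigma\otimes\xi)\,\widetilde w(s)Z^s\,\frac{ds}{2\pi i}
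\end{equation}
is equal, up to~$O(Y^{-A})$ with~$A$ arbitrary, to the integral against the measure of
\begin{equation}\label{eq:right}
\xi(\fd)\prod_{j\le M-r}\lambda_\pi(\fa_j/\fd_j)\int_{\re s\gg0}L(s,\pi\otimes\xi)\,\widetilde w(s)(Z/|\fd|)^s\,\frac{ds}{2\pi i}.
\end{equation}
Here~$\fd$ is the product of the last~$r$ ideals~$\fd_j$, and~$\xi(\fd)=\prod_j\xi_j(\fd_{M-r+j})$.

Suppose that~$\xi$ is unitary cuspidal of rank~$r$, and put~$\omega_s=\xi^\vee|\cdot|^{1-s}$. The function~$L(s,\pi\otimes\xi)$ is the finite part of the Rankin--Selberg $L$-function, multiplied by polynomial Euler factors at~$S$ and at the ramified primes. Its poles are simple, by the separation of the~$s_i$, and they occur only where~$\omega_s$ is a constituent of~$\pi$. By the functional equation and convexity, its residues are polynomially bounded in~$Hc(\xi)$, and on a line~$\re s=-x$ far to the left it is~$O\big((Hc(\xi)|s|)^{C(x+R+1)}\big)$. So if~$Z\ge(Hc(\xi))^{C_1}$, the integral in~\eqref{eq:right} equals the sum of its residues up to~$O(Z^{-A})$, for every~$A$. Below we take~$Z=Y^{1/3}$. Since~$B$ is large, the condition holds when~$Z\ge c(\xi)^{C_2}$.

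\emph{Step 3: meromorphic continuation.} Fix~$v\notin S$. Let~$\xi$ be unitary cuspidal of rank~$r\le k$. Take~$\beta\in\xi_v^\vee$ if~$\xi$ is unramified at~$v$, and~$\beta=0$ otherwise. Put~$E(s)=\prod_{\alpha\in\sigma_v}(\alpha-\beta|v|^{s-1})$, and let~$e$ be minimal with~$|v|^e>H$. Then
$$\det\Big(\lambda_\sigma(v^{e+i+j+1})-\beta|v|^{s-1}\lambda_\sigma(v^{e+i+j})\Big)_{0\le i,j<k}=\pm E(s)\prod_{\alpha\in\sigma_v}\alpha^{e+k-1},$$
because the shift operator on the solutions of the recurrence has eigenvalues~$\sigma_v$. For the same reason, the corresponding determinant for~$(\pi,\fd_j)$ vanishes if~$\deg\pi_v<k$ or if~$\beta|v|^{s-1}\in\pi_v$. In particular, it vanishes at every pole of~$L(s,\pi\otimes\xi)$. Expanding the determinant and applying Step~2 gives
$$\int_{\re s\gg0}E(s)L(s,\sigma\otimes\xi)\,\widetilde w(s)Z^s\,ds\ll_{A,w}Z^{-A}\qquad(Z\ge c(\xi)^{C_2}),$$
uniformly in~$\xi$. For smaller~$Z$ the integral is trivially~$O(Z^{c})$, with~$c$ depending on~$\sigma$, and it vanishes for~$Z$ near~$0$. By Mellin inversion, $E(s)L(s,\sigma\otimes\xi)$ is entire. Taking~$w\ge0$, evaluating at real~$s$, and replacing~$\xi$ by~$\xi|\cdot|^{it}$, we obtain
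\begin{equation}\label{eq:bound}
E(s)L(s,\sigma\otimes\xi)\ll\big(c(\xi)(2+|s|)\big)^{C(|\re s|+c)}
\end{equation}
in vertical strips. Note that~$|E(s)|\gg1$ far to the left, uniformly in~$\xi$, and that~$E$ is bounded below on suitable horizontal lines of arbitrarily large height.

\emph{Step 4: some~$L(s,\sigma\otimes\xi)$ has a pole.} Suppose that they are all entire. Apply Step~2 to the datum~$\overline\sigma$, with all~$\fa_j=1$. Up to complex conjugation, $L(s,\pi\otimes\overline\sigma)$ is a product of shifts of the~$L(s,\sigma\otimes\pi_i^\vee)$. So it is entire, and~\eqref{eq:bound} allows us to move the contour in~\eqref{eq:right} far to the left. This gives
$$\sum_\fa\lambda_{\sigma\otimes\overline\sigma}(\fa)\,w(|\fa|/Z)\ll_AZ^{-A}.$$
By Cauchy's identity the coefficients are non-negative, and the one at~$v^{ke}$ is at least~$\prod_{\alpha\in\sigma_v}|\alpha|^{2e}$. This is a contradiction.

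\emph{Step 5: removing a constituent.} Fix~$\xi$, of rank~$r$, such that~$L(s,\sigma\otimes\xi)$ has a pole at~$s_0$. Put~$\sigma'=\sigma-\omega_{s_0}$. By the Paley--Wiener theorem, we can choose~$w$ so that~$L(s,\sigma\otimes\xi)\widetilde w(s)$ has a single pole, which is simple, at~$s_0$, with residue~$1$: take~$\widetilde w=E(s)\widetilde w_0(s)/(s-s_0)^b$ for suitable~$w_0$ and~$b$. For~$\prod|\fa_j|\le Z$, consider
$$I=\int_{\re s\gg0}\ \prod_{j\le M-r}\lambda_{\sigma-\omega_s}(\fa_j)\cdot L(s,\sigma\otimes\xi)\,\widetilde w(s)Z^{s-s_0}\,\frac{ds}{2\pi i}.$$
We have~$\lambda_{\sigma-\omega_s}(\fa)=\sum_{\fb\mid\fa}\lambda_\sigma(\fa/\fb)\lambda_{-\xi^\vee}(\fb)|\fb|^{s-1}$. Moving the contour to the left therefore gives~$I=\prod_j\lambda_{\sigma'}(\fa_j)+O(Z^{-A})$.

The same formula writes~$I$ as a combination of expressions~\eqref{eq:left}. By Step~2, $I$ is approximated by the integral against the measure of
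$$\xi(\fd)\sum_{s}\ \prod_{j\le M-r}\lambda_{\pi-\omega_s}(\fa_j/\fd_j)\cdot\widetilde w(s)|\fd|^{-s}Z^{s-s_0}\operatorname{Res}_sL(\cdot,\pi\otimes\xi).$$
At each pole~$s$ we have~$\pi-\omega_s\in\mathcal A_{k-r}(H,R)$. The remaining factors do not involve the~$\fa_j$, and are bounded by a power of~$Y$ independent of~$A$. Hence~$\sigma'$ is $(k-r,M-r,B/6)$-approximable, for the original~$B$. It satisfies the other hypotheses too. By induction it is isobaric of rank~$k-r$, so~$\sigma$ is isobaric of rank~$k$. It is unramified outside~$S$ by Step~1.
\end{proof}

\section{Averaging the functional equation}\label{sec:average}

\begin{prop}\label{prop:ai}
Let~$K'/K$ be as in~\S\ref{sec:bc}. Let~$\pi'$ be a unitary cuspidal representation of~$\GL_d(\A_{K'})$, and put~$N=d[K':K]$. There is an isobaric representation of~$\GL_N(\A_K)$ whose parameter is induced from that of~$\pi'$ above every rational prime at which~$K'$ and~$\pi'$ are unramified.
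\end{prop}

By strong multiplicity one, it is enough to find a representation that works above almost all primes, including any one given unramified prime~$p_0$. Let~$\sigma_w$ be the induced parameter at a place~$w$ of~$K$. We shall show that~$\sigma$ is approximable.

\subsection{Choices}
Let~$B_0$ be large enough for Proposition~\ref{prop:euler} in rank~$N$. Take~$B$ large in terms of~$B_0$, $N$ and~$K$, and then a prime~$n=2m+1$ large in terms of~$B$. Choose~$\ell$ and~$\ell'$ as in~\S\ref{sec:bc}, different from~$p_0$ and from the primes where~$\pi'$ ramifies. Fix a place~$\lambda\mid\ell$ of~$K^+$.

We may twist by finite order characters of~$K$ unramified above~$p_0\ell'$. First twist by one which is unramified at~$\tilde\lambda$ and highly ramified at all other places of~$K$ above~$\ell$. Then twist by a Dirichlet character which is highly ramified at the primes other than~$\ell$ where~$K'$ or the new~$\pi'$ ramifies, so that~$\sigma$ has no inertia invariants there. Let~$S$ consist of the places above these primes, above~$\ell$, and above~$v_1$.

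It remains to choose~$k$ and~$q$ in~$\T(k,q)$. We fix a large~$k$ and let~$q\to\infty$. Exponents denoted~$C$ depend only on~$N$ and~$K$. Exponents denoted~$A_0$ may depend on all the choices except~$k$ and~$q$. Implied constants may depend on~$k$. A quantity is \emph{negligible} if it is~$O(q^{-A})$, where~$A\to\infty$ as~$k\to\infty$.

Let~$\mu,\nu$ denote families~$(\mu_w)_{w\notin S}$ of partitions with at most~$N$ parts, almost all empty. They give diagonal elements~$\varpi^\mu\in\GL_N(\A_K)$. Write~$|\mu|=|\det\varpi^\mu|^{-1}$, and write~$s_\mu$ for the product of the Schur functions~$s_{\mu_w}$ of the Satake parameters.

\subsection{The spectral side}
Let~$G/K^+$ be the unitary group of the antidiagonal form of rank~$n$ with entries alternately~$\pm1$. Let~$Z$ be its centre and~$U$ its upper unipotent subgroup, and put~$\psi(u)=\psi_K(\sum_{i\le m}u_{i,i+1})$. At a split place, $\psi$ is the standard generic character of~$\GL_n$. For~$h\in\GL_N(\A_K)$, let~$\mathbf m(h)=\diag(h,1_{n-2N},h^*)\in G(\A)$.

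We define a test function~$f=\prod f_v$. For~$v\mid\ell$ and~$v=v_1$, conjugate~$(\UU_v,\theta_v)$ by a diagonal matrix~$d_v$ whose successive ratios~$d_{v,i}/d_{v,i+1}$ are~$\ell^{-1}$ and~$q^{-2}$ respectively. The resulting character agrees with~$\psi$ on the intersection with~$U$. Let~$f_v$ be this character divided by the volume of its support. At the other finite places, use the normalized characteristic function of a hyperspecial subgroup. We take the standard one outside~$S$, and at~$S$ a diagonal conjugate on whose intersection with~$U$ the character~$\psi$ is trivial.

At infinity, take the $\psi$-generic discrete series with Harish-Chandra parameter~$(mk,\dots,-mk)$ at each place. Let~$f_\infty(g)$ be its formal degree times~$\langle gx,x\rangle$, for a unit vector~$x$ which is finite under a maximal compact subgroup. We can choose~$x$ so that~$\int_Uf_\infty\overline\psi\ne0$~\cite[Chapter~15]{Wal}. By~\cite{TV}, $f_\infty$ and its derivatives are~$O(\|g\|^{-A})$, where~$A\to\infty$ with~$k$.

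Then
$$\mathcal K(x,y):=\sum_{\gamma\in G(K^+)}f(x^{-1}\gamma y)=\sum_\phi\overline{\phi(x)}\phi(y),$$
where~$\phi$ runs over a finite orthonormal set of cusp forms, each lying in an irreducible representation. By~\cite[Corollaire~5.3]{Lab}, each~$\phi$ has a base change~$\tau$ to~$\GL_n(\A_K)$, compatible at the archimedean, split and unramified places. It is cuspidal because it is supercuspidal above~$\ell$. Thus~$\tau\in\T(k,q)$.

Let~$W_\phi$ be the Whittaker coefficient of~$\phi$, and let~$\delta(\nu)$ be the modulus character of the Borel subgroup at~$\mathbf m(\varpi^\nu)$. The Casselman--Shalika formula~\cite{CS} gives
$$W_\phi(\mathbf m(\varpi^\nu))=W_\phi(1)\,\delta(\nu)^{1/2}\chi_\nu(\tau).$$
Here~$\chi_\nu$ is a product of irreducible characters of~$\GL_n$ at the split places and of~$\Sp_{2m}$ at the inert places. The usual tensor product and branching rules give
\begin{equation}\label{eq:branch}
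s_\mu(\tau)=\chi_\mu(\tau)+\sum_{\nu\subsetneq\mu}a_{\mu\nu}\chi_\nu(\tau),\qquad0\le a_{\mu\nu}\le|\mu|^{A_0}.
\end{equation}

By Proposition~\ref{prop:bc}, the base change~$\tau_{K'}$ exists. The finite part of~$L(s,\pi'\times\tau_{K'})$ is~$\sum_\mu s_\mu(\sigma)s_\mu(\tau)|\mu|^{-s}$, since its Euler factors at~$S$ are trivial. It is entire because~$n>d$. Its gamma factors do not depend on~$\phi$ or~$q$, and its conductor is a constant times~$q^{4nN}$. Let~$\varepsilon(\tau)$ be its root number.

\begin{lemma}\label{lem:root}
There is a finite set of elements~$g_*\in G(\A_f)$, supported at~$S$ and independent of~$q$, and there are constants~$|c_*|\le1$, such that~$\varepsilon(\tau)\phi(y)=\sum c_*\phi(yg_*)$ for all~$\phi$. Each~$g_*$ is central away from~$\lambda$, and lies in~$Z\cdot d_\lambda\Pi_\lambda^Nd_\lambda^{-1}$ at~$\lambda$.
\end{lemma}

\begin{proof}
Up to a constant, $\varepsilon(\tau)=\prod_{w\in S}\varepsilon(\sigma_w\otimes\tau_w)$. If~$\tau_w$ is unramified, the factor at~$w$ is a constant times the value of the central character~$\omega_\tau$ at a fixed element. The same holds at the places~$w\ne\tilde\lambda$ above~$\ell$, by Deligne's formula for highly ramified twists~\cite[4.16]{Del}. At the two places above~$v_1$, the~$\sigma_w$ are unramified and the~$\tau_w$ are dual to each other, so the product of the two factors is a constant times~$\omega_{\tau_{\tilde v_1}}(-1)^N$. Since~$\omega_\tau(z)=\omega_\phi(z/\overline z)$, all these factors are given by a central translation.

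The remaining factor is a constant times~$\varepsilon(\tau_{\tilde\lambda})^N$. Let~$\zeta$ be the eigenvalue of~$\Pi_\lambda$ on the $\theta_\lambda$-line. The quotient~$\varepsilon(\tau_{\tilde\lambda})/\zeta^{n+1}$ is invariant under unramified twists, so it is a function of the central character on~$\F_\ell^\times$. Expand its $N$th power in a Fourier series, and note that~$\Pi_\lambda^n$ is central.
\end{proof}

For~$h\in\varpi^\mu\GL_N(\widehat\OO_K^S)$, put
$$J(h,\nu;g_*)=\int_{[U]^2}\mathcal K\big(u_1\mathbf m(h),u_2\mathbf m(\varpi^\nu)g_*\big)\,\psi(u_1)\overline{\psi(u_2)}\,du_1\,du_2,$$
where~$[U]=U(K^+)\backslash U(\A)$. Then
\begin{equation}\label{eq:spectral}
J(h,\nu;1)=\delta(\mu)^{1/2}\delta(\nu)^{1/2}\sum_\phi|W_\phi(1)|^2\,\overline{\chi_\mu(\tau)}\chi_\nu(\tau),
\end{equation}
and~$\sum c_*J(h,\nu;g_*)$ is the same sum weighted by~$\varepsilon(\tau)$.

\subsection{The geometric side}
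For~$0\le j\le m$, let~$w_j\in G(K^+)$ be a signed permutation matrix which exchanges the first~$j$ and last~$j$ basis vectors and fixes the others. Put
$$\Omega_j=U(K^+)\,Z(K^+)\,\GL_j(K)\,w_j\,U(K^+),$$
with~$\GL_j$ embedded as above. As usual, a double coset of~$U(K^+)$ contributes to~$J$ only if the two characters~$\psi$ agree on its stabilizer. This forces its Weyl element to be the product of the longest elements of~$G$ and of a standard Levi subgroup~$\prod\GL_{n_i}\times U(n-2j)$. It also forces its torus element to be scalar on the middle block. So only the~$\Omega_j$ contribute.

Let~$\Delta_j$ be the lower left~$j\times j$ minor. It does not vanish on~$\Omega_j$. The block with rows~$m+1,\dots,n$ and columns~$1,\dots,m$ has rank~$j$ on~$\Omega_j$, and this rank is unchanged by multiplication on either side by upper triangular matrices.

Write~$g=\mathbf m(h)^{-1}u_1^{-1}\gamma u_2\mathbf m(\varpi^\nu)$, and suppose that~$|\mu|,|\nu|\le q^{A_0}$. The number of~$\gamma$ with~$f(gg_*)\ne0$ and~$\|g_\infty\|\le T$ is~$O((qT)^{A_0})$. So in the sums over the~$\Omega_j$ we may, with negligible error, cut off~$f_\infty$ smoothly to~$\|g_\infty\|\le q$. Call the truncated function~$f^\flat$.

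If~$f^\flat(gg_*)\ne0$, then~$\Delta_j(g)$ is divisible by~$q^{2j(n-j)}$ at both places above~$v_1$, because of the conjugation by~$d_{v_1}$. It has bounded denominators at the other finite places. For~$\gamma\in\Omega_j$, the product formula applied to~$\Delta_j(\gamma)$ now gives
\begin{equation}\label{eq:product}
(|\mu||\nu|)^{-1}\le|\Delta_j(g)|_{\A_K}\ll q^{\,j[K:\Q]-4j(n-j)}.
\end{equation}

\begin{lemma}\label{lem:cells}
The following hold up to negligible errors.
\begin{enumerate}
\item If~$|\mu|,|\nu|\le2q^B$, then~$J(h,\nu;1)$ is~$c_q\delta(\mu)$ if~$\mu=\nu$ and~$0$ otherwise, where~$q^{-A_0}\ll|c_q|\ll q^{A_0}$.
\item If~$|\mu||\nu|\ll q^{4nN+1}$, then only~$\Omega_N$ contributes to~$J(h,\nu;g_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In~(1), the inequality~\eqref{eq:product} excludes all~$j\ge1$, since~$n$ is large in terms of~$B$. If~$\gamma=zu\in\Omega_0$ contributes, the middle diagonal entry shows that~$z$ is a unit, congruent to~$1$ modulo~$\ell$. As~$z\overline z=1$, it is a root of unity, so~$z=1$. The other diagonal entries then give~$\mu=\nu$. The contribution is~$\delta(\mu)$ times~$c_q=\int_{U(\A)}f\overline\psi$, which has the stated size by the choice of~$f$.

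In~(2), the function~$4j(n-j)-j[K:\Q]$ is concave in~$j$, and exceeds~$4nN+2$ at both~$j=N+1$ and~$j=m$. So~\eqref{eq:product} excludes~$j>N$. At~$\lambda$, Lemma~\ref{lem:root} shows that, up to diagonal factors, $g$ is~$\Pi_\lambda^{n-N}x$ with~$x$ in the Iwahori subgroup. The rows~$m+1,\dots,n$ of this matrix are multiples of the rows~$m+1-N,\dots,n-N$ of~$x$. The principal minor of~$x$ with indices~$m+1-N,\dots,m$ is a unit. So the block above has rank at least~$N$, which excludes~$j<N$.
\end{proof}

Choose a real~$w\in C_c^\infty(1,2)$ with~$\sum_Yw(x/Y)^2=1$ for~$x>0$, where~$Y$ runs over the powers of~$3/2$. For~$1/2<Y\le q^B$, Mellin inversion and the functional equation give
$$\sum_{\mu'}s_{\mu'}(\sigma)s_{\mu'}(\tau)\,w(|\mu'|/Y)=\varepsilon(\tau)\sum_{|\nu|\le q^{4nN+1}/Y}b_{Y,\nu}\,\chi_\nu(\tau)+O(q^{-A})$$
for every~$A$, where the~$b_{Y,\nu}\ll q^{A_0}$ do not depend on~$\tau$. Here we used~$\tau^\vee\simeq\tau^c$ and~\eqref{eq:branch} on the right.

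Multiply by~$w(|\mu|/Y)|W_\phi(1)|^2\overline{\chi_\mu(\tau)}$ and sum over~$\phi$. By~\eqref{eq:branch}, \eqref{eq:spectral} and Lemma~\ref{lem:cells}(1), only the terms with~$\mu'\supseteq\mu$ survive on the left. If~$\mu'\supsetneq\mu$ then~$|\mu'|\ge2|\mu|$, so the support of~$w$ leaves only~$\mu'=\mu$. Summing over~$Y$, we conclude that for~$|\mu|\le q^B$, up to a negligible error,
\begin{equation}\label{eq:key}
\delta(\mu)^{1/2}s_\mu(\sigma)=\sum_{Y,\nu,g_*}b_{Y,\nu,*}\,w(|\mu|/Y)\,J_N(h,\nu;g_*),\qquad b_{Y,\nu,*}\ll q^{A_0}.
\end{equation}
Here~$J_N$ is the contribution of~$\Omega_N$, formed with~$f^\flat$, and~$Y|\nu|\le q^{4nN+1}$ in each term.

\subsection{The cell~\texorpdfstring{$\Omega_N$}{Omega N}}
We show that the right side of~\eqref{eq:key} is made of Whittaker coefficients of automorphic functions on~$\GL_N$. The point is that their levels are at most~$q^C$, with~$C$ independent of~$n$.

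Let~$V\subset U$ be the subgroup whose upper left~$N\times N$ block is the identity. For~$u\in V$, let~$\xi(u)$ be the column~$(u_{i,N+1})_{i\le N}$. With~$e_N=(0,\dots,0,1)$, we have~$\psi(u)=\psi_K(e_N\xi(u))\psi'(u)$, where~$\psi'$ is invariant under conjugation by~$\mathbf m(\GL_N)$.

Suppose that~$\Delta_N(g)$ is invertible. There is a unique~$u$ in the unipotent radical of the stabilizer of the first~$N$ basis vectors' span such that~$u^{-1}g$ carries this span to that of the last~$N$. Put~$\xi(g)=\xi(u)$. By Cramer's rule, the entries of~$\overline{\xi(g)}$ are, up to sign, $N\times N$ minors of~$g$ divided by~$\Delta_N(g)$. For~$u\in V$ and~$b$ upper triangular,
$$\xi(ug)=\xi(u)+\xi(g),\qquad\xi(\mathbf m(h)gb)=h\,\xi(g).$$

Fix a term of~\eqref{eq:key}, and now allow any~$h\in\GL_N(\A_K)$ with~$Y<|\det h|^{-1}<2Y$. For~$\gamma\in\Omega_N$ we have~$|\Delta_N(g)|_{\A_K}=|\det h|/|\nu|\gg q^{-4nN-1}$. This is within a factor~$q^C$ of the upper bound in~\eqref{eq:product}. So on the support of~$f^\flat(gg_*)$, each archimedean component of~$\Delta_N(g)$ is~$\gg q^{-C}$. Moreover, the finite part of~$\Delta_N(g)$ generates a fixed fractional ideal times~$(\tilde v_1\tilde v_1^c)^{2N(n-N)\mathrm{ord}_{\ell'}(q)}$ times an integral ideal~$\fc$, where~$|\fc|\ll q^C$.

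Write~$f^\flat(gg_*)=\sum_\fc f_\fc(g)$ accordingly. For each~$\fc$ there is an ideal~$\fn$ of norm~$\ll q^C$ such that, for the~$g$ which occur,
\begin{equation}\label{eq:xi}
\xi(g)_f\in\fn^{-1}\widehat\OO_K^N,\qquad\|\xi(g)_\infty\|\ll q^C.
\end{equation}
Above~$v_1$ this follows by applying Cramer's rule to~$d_{v_1}^{-1}gd_{v_1}$, because conjugation by~$d_{v_1}$ multiplies the denominators of~$\xi$ by at most~$q^{2N}$.

For a row vector~$\eta\in\A_K^N$, define
$$\Phi_\fc(h;\eta)=\int_{[V]}\int_{[U]}\ \sum_{\gamma\in\Omega_N}f_\fc(g)\,\overline{\psi_K(\eta\,\xi(g))}\,\psi'(u)\overline{\psi(u_2)}\,du_2\,du,\qquad g=\mathbf m(h)^{-1}u^{-1}\gamma u_2\mathbf m(\varpi^\nu).$$
This is left invariant under~$\GL_N(K)$ in~$h$, since~$\GL_N(K)$ preserves~$\Omega_N$, $V$ and~$\psi'$. We have~$h\xi(g)=\xi(\gamma)-\xi(u)$, and~$\xi(\gamma)$ is rational. Hence
$$J_N(h,\nu;g_*)=\sum_\fc\int_{[U_N]}\Phi_\fc(xh;e_Nh)\,\psi(\mathbf m(x))\,dx,$$
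where~$U_N$ is the upper unipotent subgroup of~$\GL_N$.

The vectors~$\eta=e_Nh$ which occur are integral, and equal to~$e_N$ at~$S$ and at infinity. By~\eqref{eq:xi}, $\Phi_\fc(\cdot\,;\eta)$ depends only on~$\eta$ modulo~$\fn$. If~$f$ is left invariant under~$\mathbf m(x)$, with~$x\in\GL_N(\widehat\OO_K)$, then~$\Phi_\fc(hx;\eta)=\Phi_\fc(h;\eta x^{-1})$. So after multiplying~$\fn$ by a fixed ideal and by~$q^{2N}$, the function~$\Phi_\fc(\cdot\,;\eta)$ has principal level~$\fn$.

The number of~$\gamma$ contributing for given~$h,u,u_2$ is~$O(q^{A_0})$ uniformly in~$h$, because the quotient~$\gamma^{-1}\gamma'$ of any two has height~$O(q^{A_0})$. By~\eqref{eq:xi}, each archimedean derivative in~$h$ costs a factor~$O(q^C)$.

Let~$\delta_N$ be the modulus character for~$\GL_N$. Absorb~$w(|\mu|/Y)$ and~$(\delta_N/\delta)^{1/2}$, which are functions of~$|\det h|$, into~$\Phi_\fc$. Then~\eqref{eq:key} takes the following form. For~$|\mu|\le q^B$ and~$h\in\varpi^\mu\GL_N(\widehat\OO_K^S)$, up to a negligible error,
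\begin{equation}\label{eq:whit}
\delta_N(\varpi^\mu)^{1/2}s_\mu(\sigma)=\sum_{(\Phi,\Psi)}W_\Phi(h)\,\Psi(e_Nh).
\end{equation}
There are~$O(q^{A_0})$ terms. In each, $\Phi$ is a smooth function on~$\GL_N(K)\backslash\GL_N(\A_K)$ of some level~$\fn$ with~$|\fn|\ll q^C$, and~$W_\Phi$ is its Whittaker coefficient. The function~$\Psi$ is the characteristic function of a residue class modulo~$\fn$ in~$(\widehat\OO_K^S)^N$. For every invariant differential operator~$D$ we have~$\|D\Phi\|_2\ll_Dq^{A_0+C\deg D}$.

\begin{proof}[Proof of Proposition~\ref{prop:ai}]
Expand each~$\Phi$ spectrally, as~$\Phi=\int\Phi_\pi\,d\pi$. The expansion converges absolutely, with
$$\int|\Phi_\pi(x)|\,d\pi\ll(|\fn|\,\|x\|)^{C}\sum_{\deg D\le C}\|D\Phi\|_2 .$$
To see this, use a parametrix to write~$\Phi$ as a sum of convolutions of its derivatives with compactly supported functions~$f'$. Then apply Cauchy--Schwarz and bound the kernel of~$f'*f'^*$ on the diagonal, as in~\cite[\S4]{Art}.

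Apply this estimate to~$z\Phi$, for~$z$ of large degree in the centre of the enveloping algebra. It shows that the~$\pi$ with infinitesimal character larger than a suitable~$q^C$ contribute negligibly to~\eqref{eq:whit}. Only those~$\pi$ induced from cuspidal representations have non-zero Whittaker coefficients, and their finite conductors divide~$\fn^N$. So we may restrict to~$\pi\in\mathcal A_N(q^C,0)$.

For such~$\pi$, let~$b(\mu)$ be~$\delta_N(\varpi^\mu)^{-1/2}$ times the average of~$W_{\Phi_\pi}(h)\Psi(e_Nh)$ over~$h\in\varpi^\mu\GL_N(\widehat\OO_K^S)$. It is a finite sum of products of local functions~$b_w$. Let~$P_w(X)=\prod_{\alpha\in\pi_w}(1-\alpha X)$ and~$e=\mathrm{ord}_w\fn$. We claim that, for~$M\ge N$,
\begin{equation}\label{eq:local}
\sum_{\mu_w}b_w(\mu_w)\,s_{\mu_w}(X_1,\dots,X_M)=\frac{D_w(X_1,\dots,X_M)}{\prod_{j\le M}P_w(X_j)},
\end{equation}
where~$D_w$ is constant if~$e=0$, and is a polynomial of degree at most~$N(e+M)$ in general.

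The case~$e=0$ is Cauchy's identity. If~$M=N$, the left side is a Rankin--Selberg integral of~$\pi_w$ against the unramified representation with parameters~$X_j$. Scale the~$X_j$ by~$|w|^{-s}$ and apply the local functional equation~\cite[Theorem~2.7]{JPSS}. The dual integral is supported on~$\mathrm{ord}_w\det\ge-Ne$, because~$\widehat\Psi$ is supported on~$\varpi^{-e}\OO_w^N$ and the unramified Whittaker function forces dominance. The $\varepsilon$-factor is a monomial of non-negative degree. Hence~$D_w$ has degree at most~$Ne$. The case~$M>N$ follows from this and the identity
$$s_{\mu_w}(X_1,\dots,X_M)=\sum_{\#I=N}s_{\mu_w}(X_I)\prod_{i\in I,\ j\notin I}\frac{X_i}{X_i-X_j}.$$

Take~$M=2N$, with separate variables for each~$w$. By Cauchy's identity, the coefficient of the monomial indexed by~$(\fa_1,\dots,\fa_M)$ in~$\sum_\mu s_\mu(\sigma)s_\mu(X)$ is~$\prod_j\lambda_\sigma(\fa_j)$. By~\eqref{eq:local}, its coefficient in~$\sum_\mu b(\mu)s_\mu(X)$ is a fixed linear combination of products~$\prod_j\lambda_\pi(\fa_j/\fd_j)$ with~$|\fd_j|\le q^C$. The coefficients of this combination are bounded by~$q^{A_0}\sum_{|\mu|\le q^C}|b(\mu)|$, so their integrals over~$\pi$ are~$O(q^{A_0})$.

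Thus~\eqref{eq:whit} gives~\eqref{eq:approx} in the range~$\prod|\fa_j|\le q^B$, with~$H=q^C$, total mass~$O(q^{A_0})$, and negligible error. Given~$A$, choose~$k$ accordingly. Given a large~$Y$, choose the least~$q$ with~$q^B\ge Y$. Since~$B\ge2CB_0$, the datum~$\sigma$ is $(N,2N,B_0)$-approximable. Proposition~\ref{prop:euler} completes the proof.
\end{proof}

\section{Descending to the base field}\label{sec:descent}

\subsection{Proof of Theorem~\ref{thm:descent}}
Normalize the Frobenius eigenvalues to have absolute value one. Let~$S_0$ be a finite set of rational primes outside which~$F'$ is unramified, $\rho$ is unramified and pure, and the finitely many given cuspidal representations are unramified and match~$\rho$. Below, $a,b,b_0$ are distinct primes outside~$S_0$ which are~$3$ modulo~$4$.

Put~$K=F(\sqrt{-a},\sqrt{-b})$. It is unramified over~$K^+=F(\sqrt{ab})$ at all finite places, and disjoint from~$F'$ over~$F$. The given representations remain cuspidal after adjoining~$\sqrt{-a}$ and~$\sqrt{-b}$, since they have no self-twist ramified at~$a$ or~$b$.

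By Brauer's theorem, the trivial representation of~$\Gal(KF'/K)$ is~$\sum_in_i\Ind_{K_i}^K\chi_i$, where~$KF'/K_i$ is solvable and~$\chi_i$ is a character. Let~$\pi_i$ be the cuspidal representation attached to~$\rho|_{G_{K_i}}$. Apply Proposition~\ref{prop:ai} to each~$\pi_i\otimes\chi_i$. Outside~$S_0\cup\{a,b\}$, we obtain an equality of Euler data
$$\rho|_{G_K}=\sum_jm_j\Sigma_j,\qquad m_j\in\Z,$$
where the~$\Sigma_j$ are distinct cuspidal representations. They are unitary by purity. Hence, for partial $L$-functions,
$$\prod_{j,j'}L(s,\Sigma_j\times\Sigma_{j'}^\vee)^{m_jm_{j'}}=L(s,(\rho\otimes\rho^\vee)|_{G_K})=\prod_iL(s,(\pi_i\otimes\chi_i)\times\pi_i^\vee)^{n_i}.$$
If~$\chi_i\ne1$, then~$\pi_i\otimes\chi_i\not\simeq\pi_i$, because~$\pi_i$ stays cuspidal over~$KF'$. Comparing orders at~$s=1$, by the theorems of Jacquet--Shalika and Shahidi, gives~$\sum_jm_j^2=\sum_{\chi_i=1}n_i=1$. Comparing degrees fixes the sign. So~$\rho|_{G_K}$ matches a cuspidal representation~$\Sigma^{b}$ outside~$S_0\cup\{a,b\}$.

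Now fix~$a$ and~$b_0$, and put~$E=F(\sqrt{-a})$. Let~$\eta$ be the character of~$E(\sqrt{-b_0})/E$. By strong multiplicity one and~\cite{AC}, each~$\Sigma^b$ descends to a cuspidal representation~$\pi^b$ over~$E$. The representations~$\pi^b$ and~$\pi^{b_0}$ have the same base change to~$E(\sqrt{-b},\sqrt{-b_0})$, so they differ by a character of this extension. Hence one of~$\pi^{b_0}$ and~$\pi^{b_0}\otimes\eta$ is a descent of~$\Sigma^b$. That one is unramified above~$b_0$. At most one of the two has this property, so it is the same for all~$b$. Call it~$\pi$.

Any finite place of~$E$ splits in~$E(\sqrt{-b})$ for infinitely many~$b$. So~$\pi$ matches~$\rho|_{G_E}$ outside~$S_0\cup\{a\}$. The same argument with~$a$ varying descends from the fields~$F(\sqrt{-a})$ to~$F$.\qed

\subsection{Proof of Theorem~\ref{thm:regular}}
By Proposition~\ref{prop:pd}, $\rho$ satisfies the hypotheses of~\cite[Theorem~C]{BLGGT}. So it is pure, and cuspidal automorphic over a totally real Galois extension~$F'/F$. We may choose~$F'$ so that~$\rho|_{G_{F'}}$ is irreducible~\cite[\S4.5]{BLGGT}. Solvable descent~\cite[Lemma~2.2.2]{BLGGT} then gives the hypothesis of Theorem~\ref{thm:descent}.\qed

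\subsection{Proof of Theorem~\ref{thm:surfaces}}
Surfaces over~$\Q$ which are not ``challenging'' in the sense of~\cite[\S9.2]{BCGP} are automorphic by~\cite[Theorem~10.2.1]{BCGP2}. Every surface with~$\End_{\C}(A)=\Z$ is challenging. So assume that~$A$ is challenging.

By~\cite[Theorem~9.2.8, Lemma~8.3.2 and the proof of Theorem~9.3.1]{BCGP}, the representation~$H^1(A_{\overline F},\Qbar_p)$ satisfies the hypothesis of Theorem~\ref{thm:descent}, with cuspidal representations~$\pi_E$ of symplectic type. Moreover, $\Lambda(A,s)$ satisfies its functional equation. We obtain a unitary cuspidal representation~$\pi$ of~$\GL_4(\A_F)$ matching~$A$ at almost all places.

The ratio~$\Lambda(A,s+\frac12)/\Lambda(\pi,s)$ is a finite product of ratios of local factors. These factors have no poles for~$\re s\ge\frac12$, by purity for~$A$ and because~$\pi$ is unitary and generic. By the two functional equations, the ratio has no zeros or poles at all. The gamma factors have their poles in a horizontal strip, and the factors above a prime~$p$ have poles periodic under~$2\pi i/\log p$. So the factors agree at each rational prime and at infinity. The functional equations then show that the conductors have the same norm. This proves~(1) and~(2).

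For~(3), Brauer's theorem gives~$L(s,\pi,\wedge^2)=\prod_iL(s,\pi_{E_i},\wedge^2\otimes\chi_i)^{n_i}$ for partial $L$-functions. The $i$th factor is non-zero at~$s=1$. It has a pole there, which is simple, exactly when~$\chi_i=1$. So~$\pi$ is of symplectic type. Since~$\pi_\infty$ is unitary and generic with $L$-factor~$\Gamma_{\C}(s+\frac12)^2$, its parameter is two copies of that of the weight two discrete series of~$\GL_2(\R)$.

By Arthur's classification~\cite[\S2.9]{BCGP}, $\pi$ is the transfer of a cuspidal representation of~$\mathrm{PGSp}_4(\A_\Q)$ of general type. We may take it to be the holomorphic limit of discrete series of weight two at infinity, and generic at all finite places. By~\cite{RS}, it contains a paramodular newform whose level is the conductor of~$\pi$, which is that of~$A$.\qed

\end{document}
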